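\documentclass[oneside,english]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Cat}{\mathcal{C}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\arccosh}{arccosh}

\begin{document}

\title[Pinch-off with bounded mean curvature]{Pinch-off of the Mullins--Sekerka and Hele-Shaw flows with bounded mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the Mullins--Sekerka flow, and for the one-phase Hele-Shaw flow with surface tension, we construct a smooth embedded sphere in 3-dimensional Euclidean space which pinches off in finite time. The curvature blows up at a single point, where a catenoidal neck closes, while the mean curvature stays arbitrarily close to a constant.
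\end{abstract}

\maketitle

\section{Introduction}

The Mullins--Sekerka flow moves a surface by the flux of a harmonic function whose boundary values are the mean curvature. Let $U\subset\R^3$ be a ball and let $\Sigma_t=\partial\Omega_t$ be closed embedded surfaces in $U$, with outward normal $N$, mean curvature $H=\operatorname{div}N$ and normal velocity $V$. The equations are
\begin{equation}\label{flow}
\begin{gathered}
\Delta w=0\ \text{ in }U\setminus\Sigma_t,\qquad w=H\ \text{ on }\Sigma_t,\qquad \partial_Nw=0\ \text{ on }\partial U,\\
V=\kappa\,\partial_Nw^+-\partial_Nw^-,
\end{gathered}
\end{equation}
where $w^-$ and $w^+$ are the restrictions of $w$ to $\Omega_t$ and to its complement. For $\kappa=1$ this is the Mullins--Sekerka flow, the sharp interface limit of the Cahn--Hilliard equation (cf. \cite{ABC}). For $\kappa=0$ it is the one-phase Hele-Shaw flow, which describes a drop driven through a porous medium by surface tension; $U$ and $w^+$ are then only auxiliary. Both flows preserve volume and decrease area. Smooth solutions exist for a short time (cf. \cite{CHY,ES1,P}), and for all time near stable equilibria (cf. \cite{ES2,DK}). If the interface is disconnected, a small component can vanish under the Mullins--Sekerka flow. The basic question about singularities is whether a connected interface can break in two.

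It has long been expected that it can, and theories of weak solutions were designed to allow such changes of topology (cf. \cite{LS,R}). The pinching of rods by bulk diffusion has been observed and described by formal self-similar solutions in \cite{A}. For the planar Hele-Shaw flow there is numerical evidence in \cite{Al}, and in \cite{CENV} a forced lubrication model is shown to pinch in finite or infinite time. The closest rigorous result is Wheeler's recent construction of a self-similar pinch-off for the surface diffusion flow, which is a local equation (cf. \cite{W}). To our knowledge, no pinch-off has been proved for (\ref{flow}).

A related question is what must blow up at a singularity. For the mean curvature flow of embedded surfaces in $\R^3$ the answer is the mean curvature. This is due to Li--Wang \cite{LW} for closed surfaces, and to Guo \cite{G} for surfaces of bounded perimeter with free boundary on a mean convex support. It fails in high dimensions (cf. \cite{St}).

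Here we answer both questions for (\ref{flow}). Theorem \ref{main} gives, for $\kappa=0$ and for $\kappa=1$, a smooth flow of embedded spheres $\{\Sigma_t\}_{0\le t<T}$ which converges at a finite time $T$ to two convex surfaces touching at one point. Given $\varepsilon>0$ and $\gamma<1$, it can be chosen so that
\[
\sup_{0\le t<T}\|H-2\|_{L^\infty(\Sigma_t)}\le\varepsilon,\qquad \|A\|_{L^\infty(\Sigma_t)}\ge c\,(T-t)^{-\gamma},
\]
where $A$ is the second fundamental form. Thus pinch-off does occur, it can be much faster than the self-similar rate $(T-t)^{-1/3}$, and a bound on the mean curvature does not prevent it. The solutions are found by tuning one parameter. We make no claim about their stability, about self-similar pinch-off, or about the planar problem.

The proof adapts the argument of \cite{LW,G} (see also \cite{CM}). There, the bound on $H$ makes every blow-up limit a static minimal surface, and a rigidity theorem for the limits yields an a priori estimate. Next, where two sheets converge to one plane, their normalized distance solves the linearized equation, and the necks joining them are invisible because a point has zero capacity. Finally, the sign of the distance is incompatible with the linear equation. In \cite{LW,G} this contradiction excludes a singularity. For (\ref{flow}) the linear equation is
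\[
\partial_tv=-(-\Delta)^{3/2}v\qquad\text{on }\R^2,
\]
which has no maximum principle, and the contradiction excludes the survival of the neck instead.

The bound on $H$, which is a hypothesis in \cite{LW,G}, now has to be proved. We do this by Simon's scaling method \cite{Si}, combined with a Liouville theorem on the catenoid. Liouville theorems on a bubble are used in this way in \cite{BK,St}. The catenoid has one unstable mode, which we remove by a shooting argument of Wa\.zewski type, as in \cite{V}.

Section \ref{prelim} describes surfaces of revolution with a thin neck and almost constant mean curvature. Section \ref{liouville} classifies the ancient solutions of the linearized flow. Section \ref{estimates} contains the compactness theorem and the a priori estimate. The initial surface is chosen in Section \ref{hyp}. In Section \ref{closing} we show that its lifespan is finite, and in Section \ref{proof} we identify the singularity.

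\section{Preliminaries}\label{prelim}

This section covers three topics.
\begin{enumerate}
\item The local theory of (\ref{flow}) and its evolution formulas.
\item The shape of a surface with a thin neck and almost constant mean curvature.
\item A weak estimate for the velocity which is uniform as the neck closes.
\end{enumerate}

Fix $\kappa\in\{0,1\}$, $\alpha\in(\frac12,1)$ and $U=B_4$. Unless otherwise indicated, the constants $c,C>0$ depend only on $\alpha$. We write $x=(x',z)$ and $r=|x'|$. A set or a function is \emph{even} if it is invariant under $z\mapsto-z$, and \emph{symmetric} if it is also invariant under rotations about the $z$-axis. The H\"older seminorm $[\,\cdot\,]_\alpha$ always refers to the Euclidean distance in space.

We use the following result of Escher--Simonett \cite{ES1,ES2}. In the one-phase problem of \cite{ES1} there is also a fixed boundary component, whose absence does not affect the proof.

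\begin{thm}[Local Theory]\label{local}
Let $0<\beta'<\beta<1$ and let $\Sigma\subset U$ be a closed, connected, embedded $C^{2,\beta}$ surface. There are $\tau>0$ and a $C^{2,\beta}$ neighborhood of $\Sigma$, each member of which is the initial surface of a unique classical solution of (\ref{flow}) on $[0,\tau]$. The solution is smooth for $t>0$. As a $C^{2,\beta'}$ surface, it is jointly continuous in time and in the initial surface.
\end{thm}

So a smooth initial surface has a maximal solution on some interval $[0,T)$. It keeps the symmetries of the data, and it depends continuously on the data on compact subintervals.

Let $a=1$ in $\Omega_t$ and $a=\kappa$ outside, and let $L=-\Delta_{\Sigma}-|A|^2$. Green's formula gives
\begin{equation}\label{green}
\int_{\Sigma_t}V\varphi=-\int a\,\nabla w\cdot\nabla\varphi\,dx .
\end{equation}
Taking $\varphi=w$ shows that the area is non-increasing. Since $\partial_tH=LV$ along normal trajectories, for $\varphi\in C_c^\infty(U)$ and any constant $h$ we have
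\begin{equation}\label{evol1}
\frac{d}{dt}\int_{\Omega_t}\varphi=\int_{\Sigma_t}V\varphi,\qquad
\frac{d}{dt}\int_{\Sigma_t}\varphi=\int_{\Sigma_t}V(H\varphi+\partial_N\varphi),
\end{equation}
\begin{equation}\label{evol2}
\frac{d}{dt}\int_{\Sigma_t}(H-h)\varphi=\int_{\Sigma_t}V\,L\varphi+\int_{\Sigma_t}V(H-h)(H\varphi+\partial_N\varphi).
\end{equation}

We turn to the second topic. A symmetric embedded sphere $\Sigma$ meets $\{z=0\}$ in exactly one circle, because the reflection has exactly one fixed point on the profile arc. We call this circle the \emph{waist} and denote its radius by $\lambda$. The half $\Sigma^+=\Sigma\cap\{z\ge0\}$ is a disk with free boundary on the plane $\{z=0\}$.

\begin{defn}[Dumbbells]
A \emph{dumbbell} is a smooth, symmetric, embedded sphere with
\[
|H-2|\le\delta,\qquad\lambda\le\delta,\qquad\mathcal H^2(\Sigma)\le9\pi,
\]
where $0<\delta<\frac1{10}$ is the universal constant fixed in the next lemma.
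\end{defn}

Let $S$ be the unit sphere centered at $(0,0,1)$, and let $G(m)=m/\sqrt{1-m^2}$.

\begin{lem}[Shape of a Dumbbell]\label{shape}
If $\delta$ is small enough, every dumbbell has the following properties.
\begin{enumerate}
\item Next to the waist, $\Sigma^+$ is a graph $z=u(r)$ over $\lambda\le r\le\frac14$, where
\begin{equation}\label{graph}
u(r)=\int_\lambda^rG(m(\varrho))\,d\varrho,\qquad r\,m(r)=\lambda+\int_\lambda^rH\varrho\,d\varrho,
\end{equation}
and $\lambda\arccosh(r/\lambda)\le u(r)\le4r$. The rest of $\Sigma^+$ lies in $B_3\setminus B_{1/5}$, is $C^1$ close to the corresponding part of $S$, and has principal curvatures in $[\frac12,\frac32]$.
\item The intrinsic and Euclidean distances on $\Sigma^+$ are uniformly comparable. Moreover $|A|\le C(1+\lambda|x|^{-2})\le C|x|^{-1}$, and the principal curvatures satisfy
\[
|k_i(x)-k_i(y)|\le C\left(|x|^{-1-\alpha}+[H]_\alpha\right)|x-y|^\alpha
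\]
for $x,y\in\Sigma^+$ with $|x-y|\le c|x|$.
\item $c\rho^2\le\mathcal H^2(\Sigma\cap B_\rho(x))\le C\rho^2$ for $x\in\Sigma$ and $\rho\le1$.
\end{enumerate}
\end{lem}

\begin{proof}
Parametrize the profile of $\Sigma^+$ by arclength from the waist, with tangent $(r',z')=(\cos\theta,\sin\theta)$ and $\theta(0)=\frac\pi2$. Then
\begin{equation}\label{ode}
k_2=\frac{\sin\theta}{r},\qquad\theta'=k_1=H-k_2,\qquad(r\sin\theta)'=Hrr'.
\end{equation}
Since $\theta'(0)<0$, the radius increases at first. As long as it does, $m=\sin\theta$ is given by (\ref{graph}). From $1\le H\le3$ we get, for $\lambda<r\le\frac14$,
\begin{equation}\label{mbound}
\frac\lambda r\le m\le\frac\lambda r+\frac{3r}2,\qquad 1-m\ge\frac{r-\lambda}{r}\Big(1-\frac32(r+\lambda)\Big)\ge\frac{r-\lambda}{4r}.
\end{equation}
Hence the graph continues up to $r=\frac14$, and integration gives the bounds on $u$.

As $\delta\to0$, we have $m\to r$ locally uniformly on $(0,\frac14]$ and $u\to1-\sqrt{1-r^2}$ uniformly. By continuous dependence for (\ref{ode}), the profile goes on to follow the meridian of $S$ until it has swept out an area larger than $3\pi$. Now start from the other end, on the axis. There (\ref{ode}) gives
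\begin{equation}\label{pole}
k_2(r)=\int_0^1H(\tau r)\,\tau\,d\tau,\qquad r\le\tfrac14 .
\end{equation}
So from this end the profile also follows some unit sphere until it has swept out an area larger than $3\pi$. The two arcs overlap, because $\mathcal H^2(\Sigma^+)\le\frac92\pi$. At a common point, $x-N$ is close to the centers of both spheres. This proves (1).

The profile is monotone in both $r$ and $z$ along the graph and is $C^1$ close to a circular arc elsewhere. This gives the comparison of distances. The bound on $|A|$ follows from (1) and (\ref{mbound}). Away from the pole we have $|k_2'|=|k_1-k_2||r'|/r\le C|x|^{-2}$, and near the pole we have (\ref{pole}). Together with $k_1=H-k_2$, this proves (2). Lastly, (3) follows from the monotonicity formula for surfaces with $|H|\le3$.
\end{proof}

For $1\le h\le3$ and $0\le\lambda\le\delta$, let $F(r;\lambda,h)$ be the function $u(r)$ given by (\ref{graph}) with $H\equiv h$. By (\ref{mbound}), $F(r;\lambda,h)\to F(r;0,h)$ uniformly as $\lambda\to0$. The logarithm in the next lemma reflects the zero capacity of a point. It is the reason why a thin neck disappears from the linearized equation.

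\begin{lem}[Height of the Neck]\label{height}
For every dumbbell and every $h\in[1,3]$,
\begin{equation}\label{height1}
|u(r)-F(r;\lambda,h)|\le16\,r^2\sup_{[\lambda,r]}|H-h|,\qquad\lambda\le r\le\tfrac14 .
\end{equation}
Moreover, there is $0<c_0\le\delta$ so that
\begin{equation}\label{height2}
\partial_\lambda F(r;\lambda,h)\ge\tfrac14\log(r/\lambda)\qquad\text{for }0<\lambda\le2c_0r,\quad r\le\tfrac14 .
\end{equation}
\end{lem}

\begin{proof}
Replacing $H$ by $h$ changes $m(\varrho)$ by at most $(\varrho-\lambda)\sup|H-h|$. By (\ref{mbound}), $G'\le8\varrho^{3/2}(\varrho-\lambda)^{-3/2}$ between the two values. Integration gives (\ref{height1}).

For (\ref{height2}), write
\[
F=\lambda\int_1^{r/\lambda}G\Big(\frac1y+\frac{h\lambda}2\Big(y-\frac1y\Big)\Big)dy .
\]
When we differentiate in $\lambda$, only the upper limit contributes a negative term, namely $-\frac r\lambda G(m(r))$. So $\partial_\lambda F\ge-6$ at $r=2\lambda$. For larger $r$ we have $\partial_r\partial_\lambda F=G'(m)(1-h\lambda)/r\ge1/(2r)$. Thus $\partial_\lambda F\ge\frac12\log\frac r{2\lambda}-6$.
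\end{proof}

The third topic is the velocity. A H\"older bound on $w$ does not bound $V$ pointwise, but it bounds $V$ in a weak sense, however close the two halves of the dumbbell are.

\begin{lem}[Weak Estimate for the Velocity]\label{velocity}
Let $\Sigma$ be a dumbbell with $[w]_\alpha\le X$, and let $B$ be a ball of radius $\rho\le\frac1{10}$ which meets $\Sigma$. Then $\int_B|\nabla w|^2\le CX^2\rho^{1+2\alpha}$. If a function $g$ on $\Sigma$ vanishes outside $B$ and its mirror image, then
\begin{equation}\label{pairing}
\Big|\int_\Sigma Vg\Big|\le CX\rho^{1+\alpha}\left(\sup|g|+\rho^{1/2}[g]_{1/2}\right).
\end{equation}
\end{lem}

\begin{proof}
Let $d=\dist(\cdot,\Sigma)$. By Lemma \ref{shape}(3) and a covering argument, the set $\{d<s\}\cap2B$ has volume at most $Cs\rho^2$. Hence $\int_{2B}d^{-p}\le C_p\,\rho^{3-p}$ for $0<p<1$. The gradient estimate for harmonic functions gives $|\nabla w|\le CXd^{\alpha-1}$ in $2B$. Since $\alpha>\frac12$, the first claim follows.

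Normalize the last factor in (\ref{pairing}) to be one. Whitney's extension of $g$, multiplied by a cutoff, is a continuous function $\tilde g$ which is supported in $2B$ and its mirror image and satisfies $|\nabla\tilde g|\le C(\rho d)^{-1/2}$. Insert it in (\ref{green}) and take $p=\frac32-\alpha$.
\end{proof}

We apply this to the integrands in (\ref{evol1}) and (\ref{evol2}). Let $R\ge1$, $R\rho\le\frac1{10}$ and $X\rho^{1+\alpha}\le1$. Call $\varphi$ a \emph{test function at scale $\rho$} if
\begin{itemize}
\item it is even and supported in a ball of radius $R\rho$ and its mirror image;
\item $\rho^k|\nabla^k\varphi|\le R$ for $k\le3$;
\item $|x|\ge\rho/R$ on $\Sigma\cap\operatorname{spt}\varphi$.
\end{itemize}
Put $\|g\|_\rho=\sup_\Sigma|g|+\rho^\alpha[g]_\alpha$. An even function has the same H\"older seminorm on $\Sigma$ as on $\Sigma^+$. Since $\Delta_\Sigma\varphi=\Delta\varphi-\nabla^2\varphi(N,N)-H\partial_N\varphi$, Lemma \ref{shape}(2) gives, for $1\le h\le3$,
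\begin{equation}\label{test}
\begin{gathered}
\|\varphi\|_\rho+\rho\,\|H\varphi+\partial_N\varphi\|_\rho+\rho^2\|L\varphi\|_\rho\le C_R,\\
\rho^2\|(H-h)(H\varphi+\partial_N\varphi)\|_\rho\le C_R\left(\rho+X\rho^{1+\alpha}\right).
\end{gathered}
\end{equation}
In particular, by (\ref{evol1}) and (\ref{pairing}),
\begin{equation}\label{slow}
\Big|\frac d{dt}\int_{\Omega_t}\varphi\Big|+\rho\,\Big|\frac d{dt}\int_{\Sigma_t}\varphi\Big|\le C_RX\rho^{1+\alpha}.
\end{equation}

\section{Liouville Theorems for the Linearized Flow}\label{liouville}

The blow-up limits of dumbbells are planes, pairs of planes and catenoids. In this section we find all the ancient solutions of the linearized flow on them. These results take the place of the rigidity lemma in \cite{LW,G}.

\begin{defn}[Models and Linearized Flows]\label{models}
A \emph{model} is one of the following surfaces $\Gamma$, together with a region $\Omega$.
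\begin{itemize}
\item A plane, where $\Omega$ is one of its sides.
\item $\Gamma_b=\{|z|=b\}$ with $b\ge0$, where $\Omega=\{|z|>b\}$. For $b=0$ the plane is counted twice.
\item The catenoid $\Cat=\{r=\cosh z\}$, where $\Omega=\{r<\cosh z\}$, or a dilate of it.
\end{itemize}
A \emph{linearized flow} on $\Gamma$ over a closed interval $I$ is a function $W$ on $\R^3\times I$, even in the second case and symmetric in the third, such that
\[
|W(x,t)-W(y,t')|\le C_W\left(|x-y|^\alpha+|t-t'|^{\alpha/3}\right)
\]
for some constant $C_W$, and
\begin{equation}\label{linear}
\Delta W=0\ \text{ in }\R^3\setminus\Gamma,\qquad\partial_tW=LV\ \text{ on }\Gamma .
\end{equation}
Here $V$ is the distribution on $\Gamma$ defined by (\ref{green}) with $W$ in place of $w$, and the second equation holds in the sense of distributions. The flow is \emph{ancient} if $I=(-\infty,\tau]$.
\end{defn}

The definition of $V$ makes sense because $W(\cdot,t)\in H^1_{loc}$, as in Lemma \ref{velocity}. Two linearized flows on adjacent intervals which agree at the common time fit together to form one linearized flow.

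\begin{lem}[Uniqueness of Harmonic Extensions]\label{unique}
Let $Y$ be continuous on $\R^3$ and harmonic outside a model $\Gamma$, with $Y=O(|x|^\alpha)$ at infinity. If $Y=0$ on $\Gamma$, then $Y\equiv0$.
\end{lem}

\begin{proof}
Outside a large ball $B_R$, each component of the complement of $\Gamma$ lies in the cone over a slightly enlarged hemisphere or over a thin equatorial band. As $\alpha<1$, it carries a harmonic function $\Phi\ge c|x|^{\alpha'}$ with $\alpha'>\alpha$. The maximum principle gives $|Y|\le\max_{\overline B_R}|Y|+\epsilon\Phi$ there for every $\epsilon>0$. So $|Y|$ attains its maximum, which is zero by the strong maximum principle.
\end{proof}

\begin{prop}[Liouville Theorem for Flat Models]\label{flat}
An ancient linearized flow on a plane or on $\Gamma_b$ is constant.
\end{prop}

\begin{proof}
Let $g$ be the restriction of $W$ to the plane, or to the upper plane. Let $\zeta$ be a function on $\R^2$ with $\hat\zeta\in C_c^\infty(\R^2\setminus\{0\})$. Its harmonic extension decays rapidly, so it can be used in (\ref{green}). We get $\langle V,\zeta\rangle=-\langle g,p(D)\zeta\rangle$, where
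\[
p(\xi)=|\xi|\left(1+\kappa\tanh(b|\xi|)\right)
\]
and $b=\infty$ for a single plane. By (\ref{linear}), $\langle g(t),e^{(t-t_0)|D|^2p(D)}\zeta\rangle$ is independent of $t\le t_0$. It tends to zero as $t\to-\infty$, since $g$ grows at most polynomially. Hence the Fourier transform of $g(t_0)$ is supported at the origin. So $g(t_0)$ is a polynomial, and it is constant because its growth is sublinear. By Lemma \ref{unique}, $W$ is constant in space. Then $V=0$, and $W$ is also constant in time.
\end{proof}

On the catenoid we use the second variation of area,
\[
Q(V)=\int_\Cat|\nabla V|^2-|A|^2V^2 .
\]
The Gauss map is a conformal diffeomorphism onto the twice punctured sphere, and it turns $Q$ into $\int_{S^2}|\nabla V|^2-2V^2$. The Poincar\'e inequality on $S^2$ gives the classical fact that
\begin{equation}\label{index}
Q(V)\ge0\qquad\text{if }V\in L^\infty,\quad\nabla V\in L^2,\quad\int_\Cat|A|^2V=0 .
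\end{equation}
The symmetric solutions of $LV=0$ are the multiples of $1-z\tanh z$, so no nonzero one is bounded. The next lemma shows that $Q$ is finite along ancient linearized flows.

\begin{lem}[Decay of the Velocity]\label{decay}
Let $W$ be an ancient linearized flow on $\Cat$. Then $V$ and $W|_\Cat$ are smooth in space. There are constants $C_k$, depending on $W$ but not on time, so that
\[
|\nabla^kV|\le C_k|x|^{\alpha-1-k}\ \text{ on }\Cat,\qquad|\nabla W|\le C_0(1+|x|)^{\alpha-1}\ \text{ in }\Omega .
\]
\end{lem}

\begin{proof}
Fix $x_0\in\Cat$ and a time $t_0$, and let $R=|x_0|$. The function
\[
R^{-\alpha}\left(W(Rx,t_0+R^3t)-W(x_0,t_0)\right)
\]
is a linearized flow on $\Gamma=R^{-1}\Cat$, and it is bounded on $B_4\times[-1,0]$ uniformly in $(x_0,t_0)$. We call it $W$ again and put $g=W|_\Gamma$. It suffices to bound the spatial derivatives of $g$ and $V$ near $(x_0/R,0)$. The bound on $\nabla W$ in $\Omega$ then follows from the Schauder and gradient estimates.

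We claim that on a disk of fixed size about $x_0/R$,
\begin{equation}\label{psdo}
V=-\Lambda(\chi g)+E .
\end{equation}
Here $\chi$ is a cutoff, $E$ is bounded together with all its spatial derivatives, and $\Lambda$ is a time-independent pseudodifferential operator of class $S^1_{1,0}$ whose principal symbol is at least $c|\xi|$. All bounds are uniform in $x_0$. We refer to \cite[Chapter 7]{T} for the calculus.

\textbf{Case 1} ($\kappa=0$): Choose a smooth domain of uniformly bounded geometry in $R^{-1}\Omega\cap B_4$ whose boundary contains a larger disk. Let $\Lambda$ be its Dirichlet-to-Neumann operator. Then (\ref{psdo}) follows from pseudolocality.

\textbf{Case 2} ($\kappa=1$): Now $\Delta W=V\,\mathcal H^2\lfloor\Gamma$. Let $\tilde\chi$ be an even cutoff in $\R^3$ which equals one near $x_0/R$, and let $\mathcal S$ be the single layer potential. Near that point, $W+\mathcal S(\tilde\chi V)$ is harmonic and bounded in terms of $\sup|W|$. If $R$ is bounded, the restriction of $\mathcal S$ to the disk is elliptic of order $-1$, with principal symbol $(2|\xi|)^{-1}$. If $R$ is large, the two sheets are the graphs of $\pm b\,v(x')$, where $b=R^{-1}\log R$ and $v$ is smoothly close to $1$. Since $V$ is even, the opposite sheet contributes a second operator. Up to the area element, its kernel and its amplitude are
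\[
\frac1{4\pi}\left(|x'-y'|^2+b^2(v(x')+v(y'))^2\right)^{-1/2}\quad\text{and}\quad\frac1{2|\xi|}\,e^{-b(v(x')+v(y'))|\xi|}.
\]
For $|\xi|\ge1$ this amplitude is nonnegative and bounded in $S^{-1}_{1,0}$ uniformly in $b$. So the sum of the two operators is uniformly elliptic with positive principal symbol. Let $\Lambda$ be a parametrix. Since $V$ is bounded in a negative Sobolev space by (\ref{green}), we get (\ref{psdo}).

Consequently $\partial_tg+L\Lambda(\chi g)=LE$ on the disk, and $L\Lambda$ is strongly elliptic of order three. Multiply by a cutoff in space and time, which produces a commutator of order two, and mollify. The energy estimate given by G\aa rding's inequality improves a local bound on $g$ in $L^2_tH^{s}_x$ to a bound in $L^\infty_tH^{s-1/2}_x\cap L^2_tH^{s+1}_x$ on a smaller cylinder. Iteration and (\ref{psdo}) complete the proof.
\end{proof}

\begin{lem}[The Unstable Mode]\label{mode}
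There are $\mu>0$ and a bounded function $\psi$ on $\R^3$ so that $e^{\mu t}\psi$ is an ancient linearized flow on $\Cat$. Its velocity $e^{\mu t}\phi$ satisfies $Q(\phi)<0$, and $\psi$ is not constant in $B_1$.
\end{lem}

\begin{proof}
Each half of $\Omega$ is bi-Lipschitz equivalent to a half-space. So the completion $\mathcal E$ of $C_c^\infty(\R^3)$ with respect to $(\int a|\nabla\varphi|^2)^{1/2}$ embeds in $L^6(\{a=1\})$. For symmetric $V\in H^1(\Cat)$, let $\|V\|_-$ be the norm of the functional $\varphi\mapsto\int_\Cat V\varphi$ on $\mathcal E$. It is finite if $V$ has compact support. Extending $V$ to a tubular neighborhood of fixed width, we find $\|V\|_{L^2}^2\le C\|V\|_-\|V\|_{H^1}$. As $|A|^2\le2$, it follows that
\[
Q(V)\ge\|V\|_{H^1}^2-C\|V\|_{H^1}\qquad\text{if }\|V\|_-\le1 .
\]
Since $|A|\to0$ at infinity, $Q$ is weakly lower semicontinuous on $H^1$. So it has a minimizer $\phi$ on $\{\|V\|_-\le1\}$. A logarithmic cutoff of a constant shows that the minimum $-\mu$ is negative, and hence $\|\phi\|_-=1$.

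Define $\psi\in\mathcal E$ by $\int a\nabla\psi\cdot\nabla\varphi=-\int_\Cat\phi\varphi$. The Euler--Lagrange equation is $L\phi=\mu\psi$ on $\Cat$. We have $\psi\in L^6$, and $\phi\in L^p$ for $2\le p<\infty$. The local estimates on unit balls for the single layer potential ($\kappa=1$) or the Neumann problem ($\kappa=0$) show that $\psi$ is bounded and $[\psi]_\alpha<\infty$. If $\kappa=0$, we extend $\psi$ outside $\Omega$ as a bounded harmonic function, and the local boundary estimates preserve these two properties. Thus $e^{\mu t}\psi$ is a linearized flow. If $\psi$ were constant in $B_1\subset\Omega$, it would be constant in $\Omega$, hence everywhere by Lemma \ref{unique}. Then $\phi$ would vanish.
\end{proof}

We multiply $\psi$ by a constant and fix points $P_1,P_2\in B_1$ so that
\begin{equation}\label{normal}
\psi(P_1)-\psi(P_2)=1 .
\end{equation}

\begin{prop}[Liouville Theorem for the Catenoid]\label{catenoid}
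Every ancient linearized flow on $\Cat$ is a linear combination of $1$ and $e^{\mu t}\psi$.
\end{prop}

\begin{proof}
We may assume that $I=(-\infty,0]$. By (\ref{index}), $\int|A|^2\phi\ne0$. After subtracting a multiple of $e^{\mu t}\psi$, we may therefore assume that $\int|A|^2V(0)=0$, so that $Q(V(0))\ge0$. We show in three steps that $W$ is constant.

\textbf{Step 1}: \emph{$Q(V(t))$ is non-increasing.}

By Lemma \ref{decay}, $V$ is continuous in time with values in $C^\infty_{loc}$, and $f=LV$ satisfies $|\nabla^kf|\le C_k|x|^{\alpha-3-k}$. A symmetric function on $\Cat$ is a function of $|x|$. This extends $f(t)$ to a bounded radial element of $\dot H^1(\R^3)$, constant in $B_1$, which depends continuously on $t$. Let $\bar f(t)$ be the extension of $f(t)$ with least Dirichlet energy. It is bounded, harmonic outside $\Cat$, and continuous in $t$ with values in $\dot H^1$. By (\ref{linear}) and Lemma \ref{unique},
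\[
W(t)-W(t')=\int_{t'}^t\bar f(s)\,ds .
\]
The decay in Lemma \ref{decay} allows us to integrate by parts on $\Cat$ and to use (\ref{green}). We obtain
\begin{align*}
Q(V(t))-Q(V(t'))&=\int_\Cat\big(V(t)-V(t')\big)\big(f(t)+f(t')\big)\\
&=-\int_{t'}^t\!\int a\,\nabla\bar f(s)\cdot\nabla\big(\bar f(t)+\bar f(t')\big)\,dx\,ds .
\end{align*}
Hence
\begin{equation}\label{Qprime}
\frac d{dt}Q(V(t))=-2\int a\,|\nabla\bar f(t)|^2dx .
\end{equation}

\textbf{Step 2}: \emph{$V\equiv0$.}

Since $\alpha<1$, Lemma \ref{decay} bounds the integrand of $Q(V(t))$ by a fixed integrable function. So the right side of (\ref{Qprime}) tends to zero along some sequence $t_j\to-\infty$. By the Sobolev and trace inequalities in $\Omega$, $f(t_j)\to0$ in $L^2_{loc}(\Cat)$. A subsequence of $V(t_j)$ therefore converges locally smoothly to a bounded symmetric solution of $LV=0$, that is, to zero. By dominated convergence, $Q(V(t_j))\to0$. As $Q(V(0))\ge0$, (\ref{Qprime}) forces $f\equiv0$. So each $V(t)$ is a bounded symmetric solution of $LV=0$, and it vanishes.

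\textbf{Step 3}: \emph{$W$ is constant.}

By Step 2, $W$ is independent of time. If $\kappa=1$, it is harmonic on $\R^3$ with sublinear growth, and we are done. If $\kappa=0$, it has zero Neumann data in $\Omega$. Its flux through the horizontal cross sections of $\Omega$ is then independent of $z$, and vanishes at $z=0$ because $W$ is even. So the function
\[
\Psi=r^{-2}\int_0^r\partial_zW(\varrho,z)\,\varrho\,d\varrho
\]
vanishes on $\Cat$. It tends to zero at infinity by Lemma \ref{decay}. It also solves $\Psi_{rr}+\frac3r\Psi_r+\Psi_{zz}=0$, which is the axisymmetric Laplace equation in $\R^5$. By the maximum principle, $\Psi=0$. Hence $W$ is a harmonic function of $r$ alone in $\Omega$, regular on the axis, and so it is constant there. Lemma \ref{unique} completes the proof.
\end{proof}

\section{Compactness and H\"older Estimates}\label{estimates}

This section has two parts.
\begin{enumerate}
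\item Rescalings of the flow converge to a static model, and the normalized potentials converge to a linearized flow, even across a neck which shrinks to a point (see Proposition \ref{compact}).
\item The H\"older seminorm of $w$ stays bounded as long as one number, the amplitude of the unstable mode, stays bounded (see Proposition \ref{holder}).
\end{enumerate}
A \emph{flow of dumbbells} is a solution of (\ref{flow}) all of whose time slices are dumbbells. We say that it has \emph{bound} $X$ if $X\ge1$ and $[w(t)]_\alpha\le X$ at all times.

\begin{lem}[Regularity in Time]\label{time}
There is $c_1>0$ with the following property. Consider a flow of dumbbells with bound $X$, and let $X\rho^{1+\alpha}\le c_1$ and $|t-t'|\le\rho^3$. Then
\begin{equation}\label{time1}
\sup_U|w(t)-w(t')|\le CX\rho^\alpha .
\end{equation}
If in addition $\lambda(t)\le c_0\rho$, then $\lambda(t')\le2c_0\rho$ and
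\begin{equation}\label{time2}
|\lambda(t)-\lambda(t')|\,\log\frac{\rho}{\max\{\lambda(t),\lambda(t')\}}\le CX\rho^{2+\alpha}.
\end{equation}
\end{lem}

\begin{proof}
Let $x\in\Sigma_t$. Since $\Sigma_t$ is connected, there is $y\in\Sigma_t$ with $|y|\ge4\rho$ and $|x-y|\le8\rho$. Let $\varphi\ge0$ be a test function at scale $\rho$ which is supported in $B_{2\rho}(y)$ and its mirror image, with $\varphi\ge1$ on $B_\rho(y)$. If $c_1$ is small, Lemma \ref{shape}(3) and (\ref{slow}) give $\int_{\Sigma_s}\varphi\ge c\rho^2$ for all $s$ between $t$ and $t'$. The average
\[
\bar H(s)=\int_{\Sigma_s}H\varphi\Big/\int_{\Sigma_s}\varphi
\]
differs from $w(x,s)$ by at most $CX\rho^\alpha$. By (\ref{evol2}) with $h=\bar H(s)$, (\ref{pairing}) and (\ref{test}), we have $|\bar H'(s)|\le CX\rho^{\alpha-3}$. This proves (\ref{time1}) on $\Sigma_t$, and likewise on $\Sigma_{t'}$. Elsewhere $w(t)-w(t')$ is harmonic, with zero Neumann data on $\partial U$. So (\ref{time1}) follows from the maximum principle.

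Next, suppose that $\lambda(t),\lambda(t')\le2c_0\rho$. Let $\zeta\ge0$ be a fixed bump function supported in $(1,2)$, and let $\chi$ be an even cutoff equal to one on $[-8,8]$. For $\varphi=\zeta(r/\rho)\chi(z/\rho)$, Lemma \ref{shape}(1) gives
\begin{equation}\label{volume}
\int_{\Omega_t}\varphi-\int_{\Omega_{t'}}\varphi=-2\int_{\R^2}\big(u(r,t)-u(r,t')\big)\,\zeta(r/\rho)\,dx' .
\end{equation}
By (\ref{slow}), this is at most $CX\rho^{4+\alpha}$ in absolute value. Put $h=w(0,t)$. By (\ref{time1}), we have $|H-h|\le CX\rho^\alpha$ on the graph over $r\le2\rho$ at both times. So (\ref{height1}) yields
\[
\Big|\int_{\R^2}\big(F(r;\lambda(t),h)-F(r;\lambda(t'),h)\big)\,\zeta(r/\rho)\,dx'\Big|\le CX\rho^{4+\alpha},
\]
and (\ref{time2}) follows from (\ref{height2}). If $c_1$ is small, (\ref{time2}) implies $|\lambda(t)-\lambda(t')|<c_0\rho$. By continuity, the assumption $\lambda(t')\le2c_0\rho$ is therefore automatic when $\lambda(t)\le c_0\rho$.
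\end{proof}

Now consider flows of dumbbells $\{\Sigma^j_t\}_{0\le t\le t_j^*}$ with bounds $X_j$. Let $t_j\in[0,t_j^*]$, $\rho_j\to0$ and $x_j\in U$ be such that
\begin{equation}\label{scales}
X_j\rho_j^\alpha\quad\text{and}\quad\rho_j^{-1}\dist(x_j,\Sigma^j_{t_j})\quad\text{are bounded.}
\end{equation}
We assume that either $x_j=0$, or else $|x_j|/\rho_j\to\infty$ and the height $z_j$ of $x_j$ satisfies $z_j=0$ or $|z_j|/\rho_j\to\infty$. This can always be arranged by passing to a subsequence and moving $x_j$ by $O(\rho_j)$. With $h_j=w_j(x_j,t_j)$, define
\begin{equation}\label{rescale}
\Gamma^j_t=\frac{\Sigma^j_{t_j+\rho_j^3t}-x_j}{\rho_j},\qquad W_j(x,t)=\frac{w_j(x_j+\rho_jx,\,t_j+\rho_j^3t)-h_j}{X_j\rho_j^\alpha}
\end{equation}
on the corresponding time interval $I_j$. Outside $I_j$ we continue $W_j$ as a function constant in time.

\begin{prop}[Compactness]\label{compact}
Along a subsequence, $I_j$ converges to an interval $I$, which may be a point. The surfaces $\Gamma^j_t$ converge to a model $\Gamma$ which is independent of $t$, and $W_j$ converges locally uniformly to a linearized flow $W$ on $\Gamma$ over $I$.

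If $x_j=0$ and $\lambda_j(t_j)/\rho_j\to0$, then $\Gamma=\Gamma_0$. In that case, for $t'<t$ belonging to every $I_j$, the functions
\[
Z_j(r)=\frac{u_j(\rho_jr,\,t_j+\rho_j^3t)-u_j(\rho_jr,\,t_j+\rho_j^3t')}{X_j\rho_j^{2+\alpha}}
\]
converge locally uniformly on $r>0$ to $-\int_{t'}^tV\,ds$.
\end{prop}

\begin{proof}
Note that $X_j\rho_j^{1+\alpha}\to0$. By (\ref{time1}), a subsequence of $W_j$ converges to a function $W$ with the H\"older bounds of Definition \ref{models}.

We first identify the limit of the surfaces along any bounded sequence of rescaled times. Suppose that $x_j=0$. By (\ref{ode}) and (\ref{mbound}), the limit is $\Gamma_0$, a dilate of $\Cat$, or empty, according as $\lambda_j/\rho_j$ tends to zero, to a positive number, or to infinity. Suppose instead that $|x_j|/\rho_j\to\infty$. By Lemma \ref{shape}(2), the rescaled curvature tends to zero, and each half of the dumbbell contributes at most one sheet. If both halves contribute, their limits are mirror images lying on opposite sides of $\{z=0\}$. They then form either some $\Gamma_b$ or one vertical plane. In all cases the convergence is locally $C^2$, except at the origin when the neck shrinks to it.

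By (\ref{slow}), away from the image of the origin, the rescaled volume and area measures vary weakly by $O(X_j\rho_j^{1+\alpha})$ on bounded time intervals. So all these limits are the same. The common limit is not empty by (\ref{scales}), and hence is a model $\Gamma$. In particular the convergence is locally uniform in time, and $W$ is harmonic outside $\Gamma$.

Let $V_j$ and $a_j$ be associated with $W_j$ and $\Gamma_t^j$ as in (\ref{green}). By Lemma \ref{velocity}, $\nabla W_j\rightharpoonup\nabla W$ in $L^2_{loc}$ at each time, and $a_j\to a$ almost everywhere. Hence
\begin{equation}\label{weak}
\int_{\Gamma_t^j}V_j\,g\to\int_\Gamma Vg\qquad\text{for }g\in C_c^\infty(\R^3),
\end{equation}
boundedly in time. It remains to prove that $\partial_tW=LV$.

\textbf{Case 1} (the neck does not shrink to a point of $\Gamma$):

Let $\varphi\in C_c^\infty(\R^3)$. If $z_j=0$, it suffices to consider even $\varphi$, because $W$ is even. If $|z_j|/\rho_j\to\infty$, we add to $\varphi$ its mirror image, which doubles every integral. So in the original variables $\varphi$ is a test function at scale $\rho_j$. By (\ref{evol2}), (\ref{pairing}) and (\ref{test}),
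\[
\frac d{dt}\int_{\Gamma^j_t}W_j\varphi=\int_{\Gamma^j_t}V_j\,L\varphi+O\left(\rho_j+X_j\rho_j^{1+\alpha}\right).
\]
Choose $g\in C_c^\infty(\R^3)$ equal to $L_\Gamma\varphi$ on $\Gamma$. On $\Gamma_t^j$ the function $L\varphi-g$ tends to zero uniformly, and it is bounded in $C^\alpha$ by (\ref{test}). So it tends to zero in $C^{1/2}$. By (\ref{pairing}) we may replace $L\varphi$ by $g$. Then we integrate in time and pass to the limit using (\ref{weak}).

\textbf{Case 2} ($x_j=0$ and $\lambda_j(t_j)/\rho_j\to0$):

Let $\lambda_j,m_j$ and $\lambda_j',m_j'$ refer to the rescaled times $t$ and $t'$. Apply (\ref{time2}) with a fixed multiple of $\rho_j$. It shows first that $\lambda_j,\lambda_j'=o(\rho_j)$. The logarithm in (\ref{time2}) then tends to infinity, so
\begin{equation}\label{noflux}
\lambda_j-\lambda_j'=o\left(X_j\rho_j^{2+\alpha}\right).
\end{equation}
Write the second formula in (\ref{graph}) as
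\[
r\,m=\lambda-\tfrac12h_j\lambda^2+\tfrac12h_jr^2+\int_\lambda^r(H-h_j)\,\varrho\,d\varrho ,
\]
and subtract its values at the two times. We have $\partial_ru=G(m)$ with $G'(0)=1$, and $m_j(\rho_jr),m_j'(\rho_jr)\to0$. So (\ref{noflux}) gives
\[
r\,\partial_rZ_j(r)\to\int_0^r\big(W(\varrho,t)-W(\varrho,t')\big)\varrho\,d\varrho
\]
locally uniformly on $r>0$, where $W$ is evaluated on $\{z=0\}$.

The identity (\ref{volume}) holds for any $\zeta\in C_c^\infty(0,\infty)$ when $j$ is large. With (\ref{evol1}) and (\ref{weak}), it shows that $Z_j\to-\int_{t'}^tV\,ds$ as distributions on $\R^2\setminus\{0\}$. So $Z_j$ converges in $C^1_{loc}(0,\infty)$. By the last display, its limit $Z$ is $C^1$ across the origin, and
\[
\Delta Z=W(t)-W(t')\qquad\text{on all of }\R^2 .
\]
By (\ref{green}) and the H\"older bound on $W$, the pairing of $V$ with a cutoff function at scale $s$ is $O(s^{1+\alpha})$. Hence the identity $Z=-\int_{t'}^tV\,ds$ also holds across the origin. Applying $\Delta$ to it gives (\ref{linear}).
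\end{proof}

For any flow of symmetric embedded spheres in $U$, we measure the unstable mode by
\begin{equation}\label{q}
q(t)=\lambda(t)^{-\alpha}\big(w(\lambda(t)P_1,t)-w(\lambda(t)P_2,t)\big).
\end{equation}

\begin{prop}[H\"older Estimate]\label{holder}
Given $M>0$, there is $K\ge1$ with the following property. Let $\{\Sigma_t\}_{0\le t\le t^*}$ be a flow of dumbbells, where $t^*\ge0$. Suppose that
\begin{itemize}
\item $[H]_\alpha\le M$ on $\Sigma_0$;
\item $|q(t)|\le1$ for $0<t\le t^*$.
\end{itemize}
Then $[w(t)]_\alpha\le K$ for $0\le t\le t^*$.
\end{prop}

\begin{proof}
For each such flow, $\sup_t[w(t)]_\alpha$ is finite by Theorem \ref{local}. Suppose that these numbers $X_j$ tend to infinity along a sequence of flows. Choose $t_j,x_j,y_j$ so that
\[
|w_j(x_j,t_j)-w_j(y_j,t_j)|\ge\tfrac12X_j\rho_j^\alpha,\qquad\rho_j=|x_j-y_j|>0 .
\]
Since $1\le w_j\le3$, we have $X_j\rho_j^\alpha\le4$, and so $\rho_j\to0$. The functions $w_j$ are uniformly Lipschitz near $\partial U$, so $x_j$ stays away from $\partial U$. The estimate $|\nabla w_j|\le CX_j\dist(\cdot,\Sigma^j_{t_j})^{\alpha-1}$ then shows that (\ref{scales}) holds. Apply Proposition \ref{compact} to the flows restricted to $[0,t_j]$. We get a linearized flow $W$ such that $W(\cdot,0)$ is not constant.

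\textbf{Case 1} ($I=[-\tau,0]$ with $0\le\tau<\infty$):

As $M/X_j\to0$, the function $W(\cdot,-\tau)$ is constant on $\Gamma$, and hence on $\R^3$ by Lemma \ref{unique}. Continue $W$ by this constant to earlier times. By Proposition \ref{flat} or Proposition \ref{catenoid}, $W$ is constant. This is a contradiction.

\textbf{Case 2} ($I=(-\infty,0]$):

By Proposition \ref{flat}, $\Gamma$ must be a catenoid $\ell\,\Cat$, where $\ell=\lim\lambda_j(t_j)/\rho_j$. By Proposition \ref{catenoid}, $W(x,0)=\beta\,\psi(x/\ell)+\mathrm{const}$ for some $\beta\in\R$. By (\ref{normal}),
\[
\beta=W(\ell P_1,0)-W(\ell P_2,0)=\lim_{j\to\infty}\ell^\alpha q_j(t_j)/X_j=0 .
\]
This is again a contradiction.
\end{proof}

\begin{lem}[Extension Criterion]\label{extend}
Suppose that a maximal solution $\{\Sigma_t\}_{0\le t<T}$ with $T<\infty$ is a flow of dumbbells with bound $K$. Then $\lambda(t)\to0$ as $t\nearrow T$.
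\end{lem}

\begin{proof}
Otherwise $\lambda(t_i)$ is bounded below along a sequence $t_i\nearrow T$. By Lemma \ref{shape}, the surfaces $\Sigma_{t_i}\subset B_3$ have bounded curvature. Their intrinsic and Euclidean distances are uniformly comparable, because the lower bound on $u$ keeps the two halves apart. As $[H]_\alpha\le K$, the Schauder estimates show that a subsequence converges in $C^{2,1/2}$ to an embedded surface. Theorem \ref{local} then continues the flow beyond $T$.
\end{proof}

\section{Hypotheses}\label{hyp}

We now choose the initial surface. It depends on a small scale $\sigma>0$ and on a parameter $\eta\in[-2,2]$. The purpose of this section is to find $\eta$ for which the hypotheses of Proposition \ref{holder} hold.

Choose $0<\lambda_0\le\sigma^3$, depending only on $\sigma$, so small that
\begin{equation}\label{lambda0}
|F(r;\lambda_0,2)-F(r;0,2)|\le\sigma^3\qquad\text{for }\lambda_0\le r\le\tfrac14 .
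\end{equation}
Let $v_0=e^{-r^2}$ on $\R^2$. Let $\psi_*(r)$ be $\psi|_\Cat$, regarded as a function of $r\ge1$. It is bounded and $\alpha$-H\"older, and it is smooth up to $r=1$ because $\psi|_\Cat$ is smooth and even. Define $u$ by (\ref{graph}) with $\lambda=\lambda_0$ and
\begin{equation}\label{data}
H(r)=2+\sigma^\alpha(\Delta v_0)(r/\sigma)+\eta\,\lambda_0^\alpha\,\psi_*(r/\lambda_0).
\end{equation}
The second term will push the two sheets together, and the third controls the unstable mode.

By (\ref{ode}), the graph of $u$ and its mirror image join smoothly at the waist. As $\sigma\to0$, the function $u$ tends to $1-\sqrt{1-r^2}$ in $C^2[\frac18,\frac14]$ and stays bounded in $C^{2,\alpha}[\frac18,\frac14]$. We interpolate between these two functions on $[\frac18,\frac14]$ with a fixed cutoff, attach the rest of $S$, and reflect. The result is a smooth symmetric embedded sphere $\Sigma_0$, which depends continuously on $\eta$. Uniformly in $\eta$, as $\sigma\to0$,
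\begin{equation}\label{data2}
\sup_{\Sigma_0}|H-2|\to0,\qquad\mathcal H^2(\Sigma_0)\to8\pi,\qquad[H]_\alpha\le M,
\end{equation}
where $M$ depends only on $\alpha$. Let $K$ be the corresponding constant in Proposition \ref{holder}. Let $\{\Sigma_t\}_{0\le t<T}$ be the maximal solution starting from $\Sigma_0$.

\begin{lem}[The Initial Neck]\label{initial}
As $\sigma\to0$,
\[
\lambda_0^{-\alpha}\big(w(\lambda_0x,0)-w(0,0)\big)-\eta\big(\psi(x)-\psi(0)\big)\to0,
\]
locally uniformly in $x$ and uniformly in $\eta$. In particular, $q(0)-\eta\to0$.
\end{lem}

\begin{proof}
By Proposition \ref{holder} with $t^*=0$, these functions vanish at the origin and have bounded $\alpha$-H\"older seminorms. Any subsequential limit is harmonic outside $\Cat$. It is constant on $\Cat$ by (\ref{data}), since $\lambda_0/\sigma\to0$ and $\alpha<1$. So it vanishes by Lemma \ref{unique}.
\end{proof}

\begin{lem}[Persistence of the Shape]\label{persist}
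Let $\sigma$ be small and $t_1\le\min\{T,2\sigma^3\}$. If $|q|\le1$ on $[0,t_1)$, then on this interval the solution is a flow of dumbbells with bound $K$, and
\begin{equation}\label{persist1}
\sup_U|w(t)-w(0)|\le C\sigma^\alpha,\qquad\lambda(t)\le C\sigma^{2+\alpha}.
\end{equation}
\end{lem}

\begin{proof}
As long as the slices are dumbbells, Proposition \ref{holder} gives the bound $K$, and Lemma \ref{time} with $\rho=2\sigma$ gives (\ref{persist1}). The area is non-increasing. So by (\ref{data2}), the three inequalities which define a dumbbell hold with a margin when $\sigma$ is small. The claim follows by continuity.
\end{proof}

\begin{prop}[Choice of the Parameter]\label{shoot}
For every small $\sigma$ there is $\eta\in[-2,2]$ so that $|q(t)|<1$ for all $t\in[0,T)\cap[0,\sigma^3]$.
\end{prop}

\begin{proof}
Let $\mathcal A_\pm$ be the set of parameters $\eta$ for which there is $t<T$ with
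\[
\pm q(t)>1\qquad\text{and}\qquad\pm q>-1\ \text{ on }[0,t].
\]
These two sets are disjoint, and they are relatively open by Theorem \ref{local}. By Lemma \ref{initial}, $\pm2\in\mathcal A_\pm$. Since $[-2,2]$ is connected, some $\eta$ belongs to neither set. For this $\eta$ we have $|q(0)|\le1$.

Suppose that the conclusion fails for this choice along a sequence $\sigma\to0$. Let $t_0\le\sigma^3$ be the first time at which $|q|=1$. We treat the case $q(t_0)=1$, the other being the same. Put $\rho=\lambda(t_0)$, so that $\rho\le C\sigma^{2+\alpha}$ by Lemma \ref{persist}. Let
\[
t_1=\sup\left\{t<\min\{T,\,t_0+\rho^3\}\ :\ q>-1\text{ on }[0,t]\right\}>t_0 .
\]
Since $\eta\notin\mathcal A_+$, we have $|q|\le1$ on $[0,t_1)$. So Lemma \ref{persist} applies there.

Pick any $t^*\in[t_0,t_1)$. Apply Proposition \ref{compact} on $[0,t^*]$, with center $(0,t_0)$, scale $\rho$ and bound $K$. The model is $\Cat$, and $\lambda/\rho\to1$ uniformly on bounded intervals of rescaled time. If $I$ has a finite left endpoint $-\tau$, then $\lambda_0/\rho\to1$. By Lemma \ref{initial}, $W(\cdot,-\tau)$ is then a combination of $1$ and $\psi$, and we continue $W$ to earlier times by the corresponding combination of $1$ and $e^{\mu(t+\tau)}\psi$. In either case $W$ becomes ancient. Proposition \ref{catenoid}, (\ref{normal}) and $q(t_0)=1$ give
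\[
KW=e^{\mu t}\psi+\mathrm{const}.
\]
As $t^*$ was arbitrary, we conclude that
\[
\lambda(t)/\rho\to1,\qquad q(t)-e^{\mu(t-t_0)/\rho^3}\to0
\]
uniformly for $t\in[t_0,t_1)$. The first limit and Lemma \ref{extend} show that $t_1<T$. The second shows that $q(t_1)>0$. Hence $t_1=t_0+\rho^3$, and so $q(t_1)\to e^\mu>1$. This contradicts $|q|\le1$ on $[0,t_1)$.
\end{proof}

From now on, $\eta$ is the parameter given by Proposition \ref{shoot}.

\section{Separation of the Sheets}\label{closing}

Here we show that the chosen flow has a finite lifespan. At scale $\sigma$ it converges to a plane of multiplicity two, and $2u$ is the distance between the two sheets. Following \cite{LW,G}, we compare the sign of this distance with the linearized equation.

\begin{prop}[Finite Lifespan]\label{finite}
If $\sigma$ is small, then $T\le\sigma^3$.
\end{prop}

\begin{proof}
Suppose that $T>\sigma^3$ along a sequence $\sigma\to0$. By Proposition \ref{shoot} and Lemma \ref{persist}, we can apply Proposition \ref{compact} on $[0,\sigma^3]$, with center $(0,0)$, scale $\sigma$ and bound $K$. We obtain a linearized flow $W$ on $\Gamma_0$ over $[0,1]$, and
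\begin{equation}\label{Z}
\frac{u(\sigma s,\sigma^3)-u(\sigma s,0)}{\sigma^{2+\alpha}}\to Z(s)\quad\text{for }s>0,\qquad Z=-K\int_0^1V\,dt .
\end{equation}

\textbf{Step 1}: \emph{$Z$ is continuous at the origin and $Z(0)<0$.}

Let $v(t)=e^{-t|D|^3}v_0$ and $W_*=e^{-|z||D|}\Delta v$. Then $W_*$ is a linearized flow on $\Gamma_0$, with velocity $|D|^3v=-\partial_tv$. By (\ref{data}), $KW-W_*$ is constant on $\Gamma_0$ at time zero, and hence on $\R^3$ by Lemma \ref{unique}. Continue it by this constant to negative times. Proposition \ref{flat} shows that it stays constant. Therefore $KV=-\partial_tv$ and $Z=v(1)-v_0$. Since $\hat v_0>0$,
\[
Z(0)=\frac1{4\pi^2}\int_{\R^2}\big(e^{-|\xi|^3}-1\big)\,\hat v_0(\xi)\,d\xi<0 .
\]

\textbf{Step 2}: \emph{$Z(0)\ge0$.}

Fix $0<s<1$ and let $r=\sigma s$. By (\ref{data}) and Lemma \ref{persist}, we have $|H-2|\le C\sigma^\alpha$ on the graph over $[\lambda(t),r]$ for $t\in\{0,\sigma^3\}$. So (\ref{height1}) gives
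\[
|u(r,t)-F(r;\lambda(t),2)|\le Cs^2\sigma^{2+\alpha}
\]
at both times. We have $\lambda(\sigma^3)>0$, and $\lambda(\sigma^3)/r\to0$ by (\ref{persist1}). Hence (\ref{height2}) and (\ref{lambda0}) yield
\[
F(r;\lambda(\sigma^3),2)\ge F(r;0,2)\ge F(r;\lambda_0,2)-\sigma^3 .
\]
Inserting these inequalities in (\ref{Z}), we get $Z(s)\ge-Cs^2$. Letting $s\to0$ gives $Z(0)\ge0$, which contradicts Step 1.
\end{proof}

\section{Proof of the Main Theorem}\label{proof}

It remains to describe the flow as $t\nearrow T$.

\begin{thm}\label{main}
Let $\kappa\in\{0,1\}$, $0<\gamma<1$ and $\varepsilon>0$. There is a smooth solution $\{\Sigma_t\}_{0\le t<T}$ of (\ref{flow}) in $U=B_4$, with $T<\infty$, which consists of embedded spheres of revolution and has the following properties.
\begin{enumerate}
\item $|H-2|\le\varepsilon$ on $\Sigma_t$ for $0\le t<T$.
\item The radius of the waist satisfies $\lambda(t)\le C(T-t)^\gamma$ for some constant $C$. Hence
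\[
\max_{\Sigma_t}|A|\ge C^{-1}(T-t)^{-\gamma}.
\]
The curvature stays bounded outside every neighborhood of the origin.
\item $\lambda(t)^{-1}\Sigma_t$ converges locally in $C^2$ to the catenoid as $t\nearrow T$.
\item $\Sigma_t$ converges in the Hausdorff distance to the union of two closed convex surfaces which have only the origin in common.
\end{enumerate}
\end{thm}

\begin{proof}
Choose $\alpha\in(\frac12,1)$ with $\frac{2+\alpha}3\ge\gamma$, and take the flow of Section \ref{hyp} with $\sigma$ small. By Proposition \ref{finite}, $T\le\sigma^3$. By Proposition \ref{shoot} and Lemma \ref{persist}, it is a flow of dumbbells with bound $K$ on the whole interval $[0,T)$. Moving the initial time slightly forward, we may regard it as smooth up to that time.

Property (1) follows from (\ref{data2}), the maximum principle for $w(0)$, and (\ref{persist1}), once $\sigma$ is small enough.

By Lemma \ref{extend}, $\lambda(t)\to0$ as $t\nearrow T$. Fix $t<T$ and let $\rho=(T-t)^{1/3}\le\sigma$. For $t'$ close to $T$ we have $\lambda(t')\le c_0\rho$, so (\ref{time2}) applies with the roles of $t$ and $t'$ exchanged. Letting $t'\nearrow T$ gives
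\[
\lambda(t)\le CK\,(T-t)^{\frac{2+\alpha}3}.
\]
At the waist $|A|\ge k_2=1/\lambda$. Together with Lemma \ref{shape}(2), this proves (2).

The surface $\lambda(t)^{-1}\Sigma_t$ has a waist of radius one, and its mean curvature is at most $3\lambda(t)$. So (3) follows from continuous dependence for (\ref{ode}).

Lastly, let $t_i\nearrow T$. By Lemma \ref{shape} and the bound $[H]_\alpha\le K$, a subsequence of $\Sigma^+_{t_i}$ converges in the Hausdorff distance, and in $C^2$ away from the origin. Near the origin the limit is the graph (\ref{graph}) with $\lambda=0$. Its curvature $k_2$ is given there by the formula (\ref{pole}), so both principal curvatures are continuous and close to one. By Lemma \ref{shape}(1), the limit is therefore a closed, strictly convex surface which touches $\{z=0\}$ only at the origin. By (\ref{evol1}) and (\ref{pairing}), $\int_{\Omega_t}\varphi$ is Lipschitz in $t$ for every $\varphi\in C_c^\infty(U)$. So the limit does not depend on the sequence, and (4) follows by reflection.
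\end{proof}

\begin{thebibliography}{CENV}

\bibitem[A]{A} L. Aagesen et al.: Universality and self-similarity in pinch-off of rods by bulk diffusion, Nature Physics 6 (2010), 796--800.

\bibitem[ABC]{ABC} N. Alikakos, P. Bates, X. Chen: Convergence of the Cahn--Hilliard equation to the Hele-Shaw model, Arch. Rational Mech. Anal. 128 (1994), 165--205.

\bibitem[Al]{Al} R. Almgren: Singularity formation in Hele-Shaw bubbles, Phys. Fluids 8 (1996), 344--352.

\bibitem[BK]{BK} S. Brendle, N. Kapouleas: Gluing Eguchi--Hanson metrics and a question of Page, Comm. Pure Appl. Math. 70 (2017), 1366--1401.

\bibitem[CENV]{CENV} P. Constantin, T. Elgindi, H. Nguyen, V. Vicol: On singularity formation in a Hele-Shaw model, Comm. Math. Phys. 363 (2018), 139--171.

\bibitem[CHY]{CHY} X. Chen, J. Hong, F. Yi: Existence, uniqueness, and regularity of classical solutions of the Mullins--Sekerka problem, Comm. Partial Differential Equations 21 (1996), 1705--1727.

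\bibitem[CM]{CM} T. Colding, W. Minicozzi II: Smooth compactness of self-shrinkers, Comment. Math. Helv. 87 (2012), 463--475.

\bibitem[DK]{DK} D. De Gennaro, A. Kubin: Dynamical stability for the periodic modified Mullins--Sekerka flow, arXiv:2609.37201.

\bibitem[ES1]{ES1} J. Escher, G. Simonett: Classical solutions for Hele-Shaw models with surface tension, Adv. Differential Equations 2 (1997), 619--642.

\bibitem[ES2]{ES2} J. Escher, G. Simonett: A center manifold analysis for the Mullins--Sekerka model, J. Differential Equations 143 (1998), 267--292.

\bibitem[G]{G} S.-H. Guo: Extension of two-dimensional mean curvature flow with free boundary, arXiv preprint, 2018.

\bibitem[LS]{LS} S. Luckhaus, T. Sturzenhecker: Implicit time discretization for the mean curvature flow equation, Calc. Var. 3 (1995), 253--271.

\bibitem[LW]{LW} H. Li, B. Wang: The extension problem of the mean curvature flow (I), Invent. Math. 218 (2019), 721--777.

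\bibitem[P]{P} G. Prokert: Existence results for Hele-Shaw flow driven by surface tension, European J. Appl. Math. 9 (1998), 195--221.

\bibitem[R]{R} M. R\"oger: Existence of weak solutions for the Mullins--Sekerka flow, SIAM J. Math. Anal. 37 (2005), 291--301.

\bibitem[Si]{Si} L. Simon: Schauder estimates by scaling, Calc. Var. 5 (1997), 391--407.

\bibitem[St]{St} M. Stolarski: Existence of mean curvature flow singularities with bounded mean curvature, Duke Math. J. 172 (2023), 1235--1292.

\bibitem[T]{T} M. Taylor: Partial differential equations II, Applied Mathematical Sciences 116, Springer, New York (1996).

\bibitem[V]{V} J. J. L. Vel\'azquez: Curvature blow-up in perturbations of minimal cones evolving by mean curvature flow, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 21 (1994), 595--628.

\bibitem[W]{W} G. Wheeler: Pinchoff by surface diffusion, arXiv:2608.21882.

\end{thebibliography}
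\end{document}
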